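\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poi}{\mathrm{poi}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\hl}{h_{\mathrm{light}}}
\newcommand{\hh}{h_{\mathrm{heavy}}}

\title{Universal Symmetric Property Estimation with Bounded Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of symmetric properties of a distribution on $N$ elements when the samples arrive in a stream. We give one deterministic, one-pass, plug-in estimator that competes with all streaming algorithms on all continuous symmetric properties. If any algorithm with $r$ passes and $M$ bits attains error $\epsilon$ from $n$ samples, ours attains error about $2\epsilon$ from about $n$ samples, with a polynomial increase in memory. The proof rests on a lower bound showing that streaming algorithms see the low frequencies of the profile only to inverse polynomial precision. We also determine the tradeoff between samples and space for two central properties. For $(\log N/\epsilon)^{O(1)}\le M\le N^{\Omega(1)}$, entropy takes $\Theta(N/(\epsilon\log M))$ samples and distance to uniformity takes $\Theta(N/(\epsilon^2\log M))$ samples. In particular, sample optimal entropy estimation needs $N^{\Omega(1)}$ bits of memory, which answers a question of \cite{ABIS19}.
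\end{abstract}

\section{Introduction}
A property of a discrete distribution is symmetric if relabeling the domain leaves it unchanged. Entropy and distance to uniformity are the standard examples. On a domain of size $N$, both can be estimated to constant accuracy from $\Theta(N/\log N)$ independent samples \cite{VV11a,VV11b}, fewer than are needed to learn the distribution.

These savings do not require a separate estimator for each property. Acharya, Das, Orlitsky and Suresh \cite{ADOS17} showed that the profile maximum likelihood (PML) distribution is a universal plug-in estimator. Charikar, Shiragur and Sidford \cite{CSS19} made the approach more accurate and more practical by splitting the domain. They treat frequent elements empirically, and run the expensive step only on the \emph{pseudo profile} of the others. For entropy, this summary consists of just $O(\log N)$ integers. Computing it, however, takes a counter for nearly every element seen.

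This raises two questions. First, is a large memory necessary for saving the factor $\log N$? Acharya, Bhadane, Indyk and Sun \cite{ABIS19} asked whether entropy has a sample optimal estimator that uses polylogarithmic space. Second, does universality survive a limit on memory? The argument behind PML uses that the profile contains everything relevant in the sample. A streaming algorithm cannot compute the profile, and may instead use hashing, linear sketches, the order of the samples or repeated passes, in a way tailored to its property.

We answer both questions. Our estimator stores the first few samples and counts how often each of them recurs. It then splits the stored elements as in \cite{CSS19}, and fits the infrequent ones by a linear program. We prove that, up to a polynomial in the memory, no streaming algorithm does better on any continuous symmetric property. The property need not be separable.

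The main step is a lower bound. Consider the acceptance probability of a streaming algorithm as a function of the number of occurrences of one element. We show that the second differences of these functions, \emph{summed over the whole domain}, are on average at most the memory times logarithmic factors. Two distributions have the same total mass, so first differences cancel when we interpolate between them. Consequently the algorithm cannot separate distributions whose expected profiles agree to a precision that is inverse polynomial in its \emph{memory}. Without a memory limit, the corresponding precision is inverse polynomial in $N$. This is why $\log M$ replaces $\log N$ in the sample complexity.

Our contributions are the following.
\begin{itemize}
\item We give a universal one-pass estimator that competes with every multi-pass algorithm on every continuous symmetric property (Theorem~\ref{thm:universal}).
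\item We give a general method for proving memory lower bounds for symmetric properties (Theorem~\ref{thm:twin}).
\item We determine the sample complexity of entropy and distance to uniformity as a function of the memory, up to constant factors (Theorems~\ref{thm:entropy} and~\ref{thm:dtu}). At small constant accuracy, a sufficiently large polylogarithmic memory gives $\Theta(N/\log\log N)$ samples, and $O(N/\log N)$ samples require $N^{\Omega(1)}$ bits.
\end{itemize}
The polynomial overhead in memory has a large degree, which we have not optimized. Our bounds match only when the memory exceeds a fixed power of $\log N/\epsilon$. In particular, we do not settle the dependence on $\epsilon$ for a constant number of memory words, which is conjectured in \cite{AMNW22}.

\subsection{Related Work}
\noindent{\bf Unlimited memory:} For $\epsilon\ge N^{-c}$, with $c$ a small constant, the sample complexity is $\Theta(N/(\epsilon\log N))$ for entropy \cite{VV11a,JVHW15,WY16} and $\Theta(N/(\epsilon^2\log N))$ for distance to uniformity \cite{VV11b,JHW18}. Our hard instances use moment matching, as do those of \cite{WY16,JHW18}.

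\noindent{\bf Universal estimators:} Valiant \cite{Val11} gave a canonical tester for continuous symmetric properties, by proving that distributions with similar low-frequency behavior are indistinguishable. Theorem~\ref{thm:twin} is a counterpart of that result for bounded memory. Later universal methods use linear programming \cite{VV11a,VV17}, local moment matching \cite{HJW18} or PML \cite{ADOS17,CSS19,HO19}. PML is optimal for Lipschitz properties when $\epsilon\gg n^{-1/3}$ \cite{HS21}, and this range is attainable in polynomial time \cite{CJSS22}. Han \cite{Han21} showed, under a mild condition, that no plug-in estimator extends it. None of these works restricts memory. Our linear program is of the type used in \cite{ET76,VV17}.

\noindent{\bf Streaming algorithms:} The empirical entropy of a stream can be approximated in $\mathrm{poly}(\log N/\epsilon)$ space \cite{CCM10,HNO08}, which gives an estimator with $O(N/\epsilon)$ samples. With a constant number of words, $N\epsilon^{-3}\mathrm{polylog}(1/\epsilon)$ samples suffice \cite{ABIS19}, and this was improved to $N\epsilon^{-2}\mathrm{polylog}(1/\epsilon)$ in \cite{AMNW22}. Chien, Ligett and McGregor \cite{CLM10} gave small-space testers for continuous symmetric properties, and Chen, Indyk and Woodruff \cite{CIW24} studied the space needed to approximate a profile. Counting the recurrences of a sampled element goes back to \cite{AMS99}.

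\noindent{\bf Streaming lower bounds:} Tradeoffs between samples and space are known for collision probability \cite{CMVW16}, uniformity testing \cite{DGKR19}, and distinguishing random functions from permutations \cite{Din20}. These are roughly of the form $nM\gtrsim N$, and so give at most a polylogarithmic bound on $M$ when $n=N/\log N$. To our knowledge, no polynomial memory lower bound was known for sample optimal entropy estimation. Our proof uses the rectangle and direct sum arguments of information complexity \cite{BJKS04}; see \cite{BGMNW16} for their use in distributed estimation.

\subsection{Organization of the Paper}
Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:results} describes the framework and states the results, and Section~\ref{sec:analysis} proves the general theorems. Section~\ref{sec:appl} treats entropy and distance to uniformity. Three supporting lemmas are proved in the appendix.

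\section{Preliminaries}\label{sec:prelims}
Let $\Delta_N$ be the set of distributions on $[N]=\{1,\dots,N\}$, where $N\ge2$. Logarithms are natural unless a base is shown. The letters $c,C$ denote positive absolute constants that may change between occurrences. We write $\poi(y,j)=e^{-y}y^j/j!$, and $p_S$ for the restriction of a vector $p$ to a set $S$.

\begin{defn}[Symmetric property]
A function $f:\Delta_N\to\R$ is a \emph{symmetric property} if it is invariant under permutations of the coordinates. Its \emph{modulus of continuity} is
$\omega_f(\eta)=\sup\{|f(p)-f(q)|:\|p-q\|_1\le\eta\}$.
\end{defn}
Distance to uniformity, $U(p)=\sum_i|p_i-1/N|$, has $\omega_U(\eta)\le\eta$. Entropy, $H(p)=-\sum_ip_i\log p_i$, has $\omega_H(\eta)\le\eta\log(N/\eta)$ for $\eta\le1/2$ \cite[Theorem 17.3.3]{CT06}.

\begin{defn}[Streaming algorithm]
An algorithm with $r\ge1$ passes and $M\ge1$ bits reads the same sequence of i.i.d.\ samples $r$ times from left to right, and keeps at most $M$ bits between consecutive samples. Its updates and output may depend arbitrarily on its memory, the current sample, its position and pass, and an unlimited random string that is not charged to memory. Its \emph{budget} is $rM$. It \emph{estimates $f$ within $\epsilon$} if, for every $p\in\Delta_N$, its output is within $\epsilon$ of $f(p)$ with probability at least $2/3$.
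\end{defn}
Our lower bounds hold in this permissive model. Our own algorithm is deterministic and uniform, and we count all of its working space.

A \emph{histogram} is a finitely supported nonnegative measure $h$ on $(0,1]$. We identify a vector $u$ with the histogram $\sum_{i:u_i>0}\delta_{u_i}$. Define
\[
T_h(x)=h((x,\infty)),\qquad d(h,h')=\int_0^1|T_h(x)-T_{h'}(x)|\,dx .
\]
For vectors of the same length, $d$ is the sorted $\ell_1$ distance, that is, the least $\ell_1$ distance over relabelings. If $\varphi$ is absolutely continuous and $\varphi(0)=0$, then
\begin{equation}\label{eq:parts}
\int\varphi\,dh-\int\varphi\,dh'=\int_0^1\varphi'(x)\,(T_h(x)-T_{h'}(x))\,dx .
\end{equation}
Hence $d(h,h')$ is the supremum of the left side over $1$-Lipschitz functions $\varphi$ with $\varphi(0)=0$.

We convert a histogram to a vector $R_k(h)\in[0,1]^k$ by a deterministic version of the quantile rounding of \cite{HJW18}:
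\[
R_k(h)_i=\int_0^1\min\{1,(T_h(x)-i+1)_+\}\,dx .
\]
\begin{lemma}\label{lem:round}
Let $u=R_k(h)$.
\begin{enumerate}
\item For every $q\in[0,1]^k$ we have $d(u,q)\le d(h,q)$.
\item If $h$ is supported on $(0,b]$ and has total weight at most $k$, then $u\in[0,b]^k$, $\sum_iu_i=\int x\,dh$, and $|T_u-T_h|\le1$. In particular $d(u,h)\le b$.
\end{enumerate}
\end{lemma}

\section{Main Results}\label{sec:results}
Our first theorem says that a single output distribution serves every symmetric property about as well as any streaming algorithm designed for that property.

\begin{thm}\label{thm:universal}
There is an absolute constant $C$ such that the following holds for all positive integers $n_0,B$ and $Z\ge C(B+\log(n_0N))$. There is a deterministic one-pass algorithm that uses $Z^C$ bits, reads at most $(1+4/Z)n_0+2Z^{48}$ samples from $p\in\Delta_N$, and outputs a distribution $\hat p\in\Delta_N$. With probability at least $0.99$, the bound
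\[
|f(\hat p)-f(p)|\le2\epsilon+3\,\omega_f(1/Z)
\]
holds simultaneously for all symmetric properties $f$ and all $\epsilon$ such that some algorithm with budget $B$ estimates $f$ within $\epsilon$ from $n_0$ samples.
\end{thm}

The estimator knows neither $f$ nor the competing algorithm. For entropy and distance to uniformity, taking $Z$ polynomial in $\log N/\epsilon$ makes the continuity term negligible. To explain the proof we need two definitions.

\begin{defn}[Expected profile]
For a histogram or vector $h$, let
\[
\psi_n(h)(j)=\int x\,\poi(nx,j)\,dh(x),\qquad j=0,1,2,\dots
\]
For a distribution $p$, the quantity $n\psi_n(p)(j)/(j+1)$ is the expected number of elements that occur $j+1$ times among $\Poi(n)$ samples.
\end{defn}

\begin{defn}[Twins]
Throughout, $\Lambda=Z^3$, and $Z_0$ is a sufficiently large absolute constant. A pair of integers $(n,Z)$ is \emph{admissible} if
\[
Z\ge Z_0,\qquad Z\ge\log_2(2nN),\qquad n\ge\Lambda^{16}.
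\]
Distributions $p,q\in\Delta_N$ are \emph{$(n,Z)$-twins} if they differ only in coordinates where both are at most $\Lambda/n$, and $\|\psi_n(p)-\psi_n(q)\|_1\le\Lambda^{-4}$.
\end{defn}

The precision $\Lambda^{-4}$ can be as coarse as $1/\mathrm{polylog}(nN)$. Twins may therefore be easy to tell apart with unlimited memory. Our main technical result is that a small memory does not suffice.

\begin{thm}\label{thm:twin}
Let $(n,Z)$ be admissible, and let $p,q$ be $(n,Z)$-twins. If an algorithm with budget at most $Z$ estimates a symmetric property $f$ within $\epsilon$ from at most $(1-1/Z)n$ samples, then
\[
|f(p)-f(q)|\le2\epsilon+2\,\omega_f(1/Z).
\]
\end{thm}

So it is enough to find any twin of the unknown distribution, and Algorithm~\ref{alg} does this approximately. As in \cite{CSS19}, one part of the sample selects a set $S$ of infrequent elements, and another part supplies their frequencies. The vector $\hat\psi$ is a small sample from their $S$-pseudo profile, weighted by probability.

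\begin{algorithm}[H]
\caption{Universal estimation in small space, with parameters $(n,Z)$}\label{alg}
\begin{algorithmic}[1]
\State Set $\Lambda=Z^3$, $m=\Lambda^{14}$ and $n_1=\lceil n/Z\rceil$. Store the first $m$ samples $Y_1,\dots,Y_m$.
\State Let $A_i$ be the frequency of $i$ in the next $n_1$ samples, and $X_i$ its frequency in the following $n$ samples. Let $S=\{i:A_i\le\Lambda n_1/(2n)\}$. Keep $A_i$ and $X_i$ only for the stored elements.
\State Set $\hat\psi(j)=\frac1m|\{t:Y_t\in S,\ X_{Y_t}=j\}|$ for $0\le j\le3\Lambda$.
\State Over variables $z_y\ge0$, indexed by $y\in\{\Lambda^{-7},2\Lambda^{-7},\dots,\Lambda\}$, minimize $\sum_yz_y/y$ subject to
\[
\sum_yz_y\le1,\qquad\sum_{j=0}^{3\Lambda}\Big|\sum_yz_y\,\poi(y,j)-\hat\psi(j)\Big|\le2\Lambda^{-6}.
\]
\State Set $\hl=\sum_y(nz_y/y)\,\delta_{y/n}$.
\State Set $\hh=\frac1m\sum_t x_t^{-1}\delta_{x_t}$, where $x_t=X_{Y_t}/n$, summing over $t$ with $Y_t\notin S$ and $x_t>0$.
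\State \textbf{return} $\hat p=v/\|v\|_1$, where $v=R_N(\hl+\hh)$.
\end{algorithmic}
\end{algorithm}

If the program is infeasible or $v=0$, the output is arbitrary. For admissible parameters the algorithm reads at most $(1+2/Z)n$ samples and stores $O(Z^{43})$ bits during the pass. The remaining steps take $\mathrm{poly}(Z)$ time and space.\footnote{The numbers $\poi(y,j)$ in the program may be rounded to multiples of $\Lambda^{-8}$. The proof has enough slack for this.} The output has $\mathrm{poly}(Z)$ distinct entries, and is given as a list of values with multiplicities.

\begin{thm}\label{thm:alg}
Let $(n,Z)$ be admissible and $p\in\Delta_N$. With probability at least $0.99$, there is an $(n,Z)$-twin $q$ of $p$ such that the output of Algorithm~\ref{alg} satisfies $d(\hat p,q)\le1/Z$.
\end{thm}

Together, Theorems~\ref{thm:twin} and~\ref{thm:alg} reduce the tradeoff for any continuous symmetric property to one question: how much can it differ between twins? We answer this for our two examples. In the next two theorems $c$ and $C$ are absolute constants, $0<\epsilon\le c$, and $W=rM\log N/\epsilon$.

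\begin{thm}\label{thm:entropy}
If $W\le N^{1/50}$, every algorithm with $r$ passes and $M$ bits that estimates entropy within $\epsilon$ needs at least $cN/(\epsilon\log W)$ samples. Conversely, if $(\log N/\epsilon)^C\le M\le N$, then Algorithm~\ref{alg} estimates entropy within $\epsilon$ using $M$ bits and at most $CN/(\epsilon\log M)$ samples.
\end{thm}

\begin{thm}\label{thm:dtu}
If $W\le N^{1/50}$, every algorithm with $r$ passes and $M$ bits that estimates distance to uniformity within $\epsilon$ needs at least $cN/(\epsilon^2\log W)$ samples. Conversely, if $(\log N/\epsilon)^C\le M\le N$, then Algorithm~\ref{alg} achieves $d(\hat p,p)\le\epsilon$ with probability $0.99$, using $M$ bits and at most $CN/(\epsilon^2\log M)$ samples. In particular it estimates distance to uniformity within $\epsilon$.
\end{thm}

The bounds match up to constants when $(\log N/\epsilon)^C\le M\le N^{1/150}$ and $r\le M$. At the top of this range they equal the sample complexities for unlimited memory. Moreover, an entropy estimator that uses $O(N/(\epsilon\log N))$ samples must have $W\ge N^{\Omega(1)}$.

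\section{Analysis of the General Framework}\label{sec:analysis}
We begin with two lemmas on streaming algorithms and use them to prove Theorem~\ref{thm:twin}. We then analyze Algorithm~\ref{alg}. For distributions on a finite set, write $\mathsf h^2(P,Q)=\sum_\tau(\sqrt{P(\tau)}-\sqrt{Q(\tau)})^2$. This is at most the Kullback--Leibler divergence.

The first lemma bounds a mixed second difference by \emph{squared} Hellinger distances. The square is what allows us to sum over the domain later.

\begin{lemma}\label{lem:four}
For $a,b\in\{0,1\}$, let $P_{ab}(\tau)=\alpha_a(\tau)\beta_b(\tau)$ be probability distributions, where $\alpha_a,\beta_b\ge0$. Then every event $E$ satisfies
\[
|(P_{11}-P_{10}-P_{01}+P_{00})(E)|\le3\,\mathsf h^2(P_{10},P_{00})+3\,\mathsf h^2(P_{01},P_{00}).
\]
\end{lemma}
\begin{proof}
The signed measure on the left is $(\alpha_1-\alpha_0)(\beta_1-\beta_0)$, and its total mass is zero. It therefore suffices to bound the mass of its negative part. Consider $\tau$ with $\alpha_1>\alpha_0$ and $\beta_1<\beta_0$; the other case is symmetric. Put
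\[
u=(\sqrt{\alpha_1}-\sqrt{\alpha_0})\sqrt{\beta_0}=\sqrt{P_{10}}-\sqrt{P_{00}},\qquad
v=\sqrt{\alpha_0}(\sqrt{\beta_0}-\sqrt{\beta_1})=\sqrt{P_{00}}-\sqrt{P_{01}}.
\]
Expand $\alpha_1-\alpha_0=(\sqrt{\alpha_1}-\sqrt{\alpha_0})^2+2\sqrt{\alpha_0}(\sqrt{\alpha_1}-\sqrt{\alpha_0})$. Against the first term use $\beta_0-\beta_1\le\beta_0$. Against the second use $\beta_0-\beta_1\le2\sqrt{\beta_0}(\sqrt{\beta_0}-\sqrt{\beta_1})$. This gives
$(\alpha_1-\alpha_0)(\beta_0-\beta_1)\le u^2+4uv\le3(u^2+v^2)$. Sum over $\tau$.
\end{proof}

Fix a deterministic algorithm with budget $B$ that reads $n_0$ samples and outputs a bit. Let $K$ be the power of two in $[N,2N)$. For $\mu\in[0,\infty)^N$, define the \emph{$\mu$-stream} as follows. Draw independent counts $\xi_{i,s}\sim\Poi(\mu_i/K)$ for $i\in[N]$ and $s\in[K]$. Slot $s$ lists $\xi_{i,s}$ copies of each element $i$, in uniformly random order, and the stream is the concatenation of the slots. Its length is $\Poi(\|\mu\|_1)$. Given the length, its entries are i.i.d.\ from $\mu/\|\mu\|_1$. We run the algorithm on the first $n_0$ entries. A shorter stream is read in full in each pass, and the output is then declared to be $0$.

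Given that $i$ occurs $x$ times in total, its occurrences fall in independent uniform slots. Let $g_i(x)$ be the probability of output $1$ when $x$ copies of $i$ are placed in this way. The function $g_i$ depends on the other coordinates of $\mu$, but not on $\mu_i$. Write $\nabla^2g(x)=g(x+2)-2g(x+1)+g(x)$.

\begin{lemma}\label{lem:curv}
For every $\mu$,
\[
\sum_{i=1}^N\sum_{x\ge0}\min\{\poi(\mu_i,x),\poi(\mu_i,x+1)\}\,|\nabla^2g_i(x)|\le C(B+\log n_0)\log N .
\]
\end{lemma}
\begin{proof}
Let $I\subseteq[K]$ be a dyadic interval with at least two slots. Give its left half to one player, its right half to a second player, and all other slots to a third. The players can simulate the algorithm by sending its memory three times per pass. In the first pass they also send the number of entries read so far, capped at $n_0$. The third player announces the output. The resulting transcript $\Pi_I$ has $O(B+\log n_0)$ bits.

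Fix $i$, and let $\xi_i=(\xi_{i,s})_s$. Let $P_I(\xi)$ be the law of $\Pi_I$ when $\xi_i$ is set to $\xi$, and let $\bar P_I$ be its law on the $\mu$-stream. The set of inputs producing a given transcript is a product set, and the remaining randomness is independ across the players. So the probability of a transcript under $P_I(\xi)$ is a product of three factors, each depending only on one player's part of $\xi$.

Define $D_{I,i}(\xi)=\mathsf h^2(P_I(\xi),\bar P_I)$. Its expectation over $\xi_i$ is at most the mutual information $\mathrm I(\xi_i;\Pi_I)$. The vectors $\xi_1,\dots,\xi_N$ are independent, so
\begin{equation}\label{eq:info}
\sum_i\E D_{I,i}(\xi_i)\le\sum_i\mathrm I(\xi_i;\Pi_I)\le\mathrm I(\xi_1,\dots,\xi_N;\Pi_I)\le C(B+\log n_0).
\end{equation}

Let $G(\xi)$ be the probability of output $1$ when $\xi_i$ is set to $\xi$. Let $\xi$ consist of $x$ independent uniform points, and let $s,t$ be two further independent uniform slots. With $e_s$ the unit vector of slot $s$,
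\[
\nabla^2g_i(x)=\E\big[G(\xi+e_s+e_t)-G(\xi+e_s)-G(\xi+e_t)+G(\xi)\big].
\]
The case $s=t$ contributes at most $2/K$ in absolute value. If $s\ne t$, exactly one dyadic interval $I$ has $s$ and $t$ in opposite halves. The four laws of $\Pi_I$ then have the form required by Lemma~\ref{lem:four}. By that lemma and the triangle inequality for $\mathsf h$, the expression in brackets has absolute value at most
\[
6\big(D_{I,i}(\xi+e_s)+D_{I,i}(\xi+e_t)+2D_{I,i}(\xi)\big).
\]
For a given $I$, each slot has at most $|I|/2$ possible partners. Let $\bar D_{I,i}(x)$ be the mean of $D_{I,i}$ over $x$ independent uniform points. Summing over the partner, and then extending the sum over the other slot to all of $[K]$, we obtain
\[
|\nabla^2g_i(x)|\le\frac2K+6\sum_I\frac{|I|}K\big(\bar D_{I,i}(x)+\bar D_{I,i}(x+1)\big).
\]
Multiply by the weight in the statement and sum over $x$ and $i$. Since $\sum_x\poi(\mu_i,x)\bar D_{I,i}(x)=\E D_{I,i}(\xi_i)$, the total is at most
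\[
\frac{2N}K+12\sum_I\frac{|I|}K\sum_i\E D_{I,i}(\xi_i).
\]
The lemma follows from \eqref{eq:info} and $\sum_I|I|/K=\log_2K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
Let $S$ be the set of coordinates where $p$ and $q$ differ, and let $k=|S|$. If $k\Lambda/n\le1/Z$, then $\|p-q\|_1\le1/Z$ and we are done. So assume $n/k<\Lambda Z$. Suppose, for a contradiction, that $f(q)-f(p)>2\epsilon+2\omega_f(1/Z)$. Make the algorithm output $1$ when its estimate exceeds $(f(p)+f(q))/2$, and $0$ otherwise.

\medskip\noindent\emph{A path of priors.}
Let $\pi_0$ and $\pi_1$ be the empirical distributions of $(np_i)_{i\in S}$ and $(nq_i)_{i\in S}$. They are supported on $[0,\Lambda]$ and have the same mean. Let $J=3\Lambda$, let $\nu$ be uniform on $\{1,\dots,J\}$, and set
\[
\kappa=\frac1{1000Z}\min\Big\{1,\frac n{kJ}\Big\},\qquad
\pi^t=(1-\kappa)\big((1-t)\pi_0+t\pi_1\big)+\kappa\nu\quad(0\le t\le1).
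\]
Note that
\begin{equation}\label{eq:kappa}
\frac n{k\kappa}=1000Z\max\{n/k,J\}\le3000\Lambda Z^2 .
\end{equation}
Draw $\mu_i\sim\pi^t$ independently for $i\in S$, and put $\mu_i=np_i$ elsewhere. Let $a(t)$ be the probability of output $1$ on the resulting $\mu$-stream.

\medskip\noindent\emph{The endpoints are far apart.}
Take $t=0$ and $v=\mu/n$. The count $T_{v_S}(x)$ is binomial, so its standard deviation is at most the square root of its mean. It vanishes for $x\ge J/n$, and its mean integrates to at most $1+\kappa kJ/n\le2$. By Cauchy--Schwarz,
\[
\E\,d(v,p)\le\sqrt{2J/n}+\kappa(1+kJ/n)\le\frac3{1000Z}.
\]
Here the second term accounts for the difference between $\pi^0$ and $\pi_0$. Thus $d(v,p)\le1/(2Z)$ with probability at least $0.994$. In that case $d(v/\|v\|_1,p)\le1/Z$ and $\|\mu\|_1\ge(1-1/(2Z))n$. By Chebyshev's inequality, the stream is then too short with probability at most $4Z^2/n\le0.004$. Hence $a(0)\le1/3+0.01$. The same argument gives $a(1)\ge2/3-0.01$.

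\medskip\noindent\emph{The derivative is small.}
We bound $a'(t)$ for each fixed random string of the algorithm; averaging preserves the bound. Let $D(x)=\int\poi(y,x)\,d(\pi_1-\pi_0)(y)$. By the product rule,
\[
a'(t)=(1-\kappa)\sum_{i\in S}\E_\mu\sum_xg_i(x)D(x).
\]
We have $\sum_xD(x)=\sum_xxD(x)=0$. The discrete Taylor formula
\[
g(x)=g(0)+x(g(1)-g(0))+\sum_{j\ge0}(x-j-1)_+\nabla^2g(j)
\]
therefore gives
\begin{equation}\label{eq:deriv}
|a'(t)|\le\sum_{i\in S}\sum_{j\ge0}|D_2(j)|\;\E_\mu|\nabla^2g_i(j)|,\qquad D_2(j)=\sum_x(x-j-1)_+D(x).
\end{equation}
Since $x\,\poi(y,x)=y\,\poi(y,x-1)$, the twin condition implies
\begin{equation}\label{eq:D2}
|D_2(j)|\le\sum_xx|D(x)|=\frac nk\|\psi_n(p)-\psi_n(q)\|_1\le\frac nk\Lambda^{-4}.
\end{equation}

For $j<J$, the value $\mu_i=j+1$ has probability at least $\kappa/J$. At this value $\poi(\mu_i,j)=\poi(\mu_i,j+1)\ge1/(e\sqrt J)$, by Stirling's bound. Recall that $g_i$ is independent of $\mu_i$. Averaging Lemma~\ref{lem:curv} over $\mu$ thus yields
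\[
\sum_{i\in S}\sum_{j<J}\E_\mu|\nabla^2g_i(j)|\le CJ^{3/2}Z^2/\kappa .
\]
By \eqref{eq:kappa} and \eqref{eq:D2}, the terms of \eqref{eq:deriv} with $j<J$ sum to at most $C\Lambda^{-4}\Lambda^{5/2}Z^4=CZ^{-1/2}$.

For the other terms, use $|\nabla^2g_i|\le2$ and $\sum_{j\ge J}(x-j-1)_+\le2^{x-J}$. As $\sum_x2^x\poi(y,x)=e^y$, they sum to at most $4Ne^\Lambda2^{-3\Lambda}\le4N2^{-\Lambda}$. Hence $|a'(t)|\le0.1$ when $Z_0$ is large. This contradicts $a(1)-a(0)>0.3$.
\end{proof}

We turn to the algorithm. We have $\sum_j|\frac d{dx}(x\,\poi(nx,j))|\le1+2nx$. So \eqref{eq:parts} shows that histograms supported on $(0,\Lambda/n]$ satisfy
\begin{equation}\label{eq:lip}
\|\psi_n(h)-\psi_n(h')\|_1\le3\Lambda\,d(h,h').
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The threshold defining $S$ is at least $Z^2/2$. By Chernoff bounds, except with probability $Ne^{-Z^2/8}$,
\[
p_i\le\Lambda/n\ \text{ for all }i\in S,\qquad p_i\ge\Lambda/(12n)\ \text{ for all }i\notin S .
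\]
Condition on such a set $S$. It is independent of the stored samples and of the counts $X_i$.

\medskip\noindent\emph{Elements in $S$.}
Let $\tilde\psi(j)=\sum_{i\in S}p_i\mathbf 1\{X_i=j\}$. Given the counts, $\hat\psi$ is an average of $m$ independent vectors of norm at most one. On $j\le3\Lambda$ its mean is $\tilde\psi$, and its expected squared $\ell_2$ error is at most $1/m$.

Changing one of the last $n$ samples changes $\tilde\psi$ by at most $2\sqrt2\Lambda/n$ in $\ell_2$. The Efron--Stein inequality gives $\E\|\tilde\psi-\E\tilde\psi\|_2^2\le4\Lambda^2/n$. Le Cam's inequality, $\|\mathrm{Bin}(n,x)-\Poi(nx)\|_1\le2nx^2$, gives $\|\E\tilde\psi-\psi_n(p_S)\|_1\le2\Lambda^2/n$. Altogether,
\[
\E\sum_{j\le3\Lambda}|\hat\psi(j)-\psi_n(p_S)(j)|\le\sqrt{3\Lambda+1}\Big(\frac1{\sqrt m}+\frac{2\Lambda}{\sqrt n}\Big)+\frac{2\Lambda^2}n=O(\Lambda^{-13/2}).
\]
The sum is therefore at most $\Lambda^{-6}$, except with probability $O(\Lambda^{-1/2})$. Assume that it is.

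For each $i\in S$ with $p_i>0$, place weight $p_i$ on the smallest grid point $y\ge np_i$. Since $\|\Poi(y)-\Poi(y')\|_1\le2|y-y'|$, this is a feasible solution of the linear program. Its objective is at most $|S|/n$. Hence $\hl$ has total weight at most $|S|$. A Poisson variable of mean at most $\Lambda$ exceeds $3\Lambda$ with probability at most $2^{-\Lambda}$. So the constraints imply
\[
\|\psi_n(\hl)-\psi_n(p_S)\|_1\le4\Lambda^{-6},\qquad\text{and hence}\qquad\Big|\int x\,d\hl-\sum_{i\in S}p_i\Big|\le4\Lambda^{-6}.
\]
Start from $R_{|S|}(\hl)$. Either only raise or only lower its coordinates, staying in $[0,\Lambda/n]$, until their sum is $\sum_{i\in S}p_i$. This is possible because $p_S\in[0,\Lambda/n]^S$. Call the result $q_S$, and put $q_i=p_i$ outside $S$. By Lemma~\ref{lem:round},
\[
d(q_S,\hl)\le\Lambda/n+4\Lambda^{-6}\le5\Lambda^{-6}.
\]
By \eqref{eq:lip}, $\|\psi_n(q)-\psi_n(p)\|_1\le15\Lambda^{-5}+4\Lambda^{-6}\le\Lambda^{-4}$. Thus $q$ is a twin of $p$.

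\medskip\noindent\emph{Elements outside $S$.}
Let $u_i=X_i/n$. Given the counts, $T_{\hh}(x)$ is an average of $m$ independent variables in $[0,\min\{n,1/x\}]$, and its mean is $\sum_{i\notin S:u_i>x}p_i/u_i$. As a function of $x$, this mean is within $\sum_{i\notin S}|p_i-u_i|$ of $T_{u_{\bar S}}$ in $L^1$. The same bound holds for $d(u_{\bar S},p_{\bar S})$. Therefore
\[
\E\,d(\hh,p_{\bar S})\le\frac{1+\log n}{\sqrt m}+2\sum_{i\notin S}\sqrt{\frac{p_i}n}\le\frac{1+\log n}{\sqrt m}+2\sqrt{\frac{12}\Lambda}=O(Z^{-3/2}).
\]
Except with probability $O(Z^{-1/2})$, this distance is at most $1/(4Z)$. Then $d(\hl+\hh,q)\le1/(2Z)$, and Lemma~\ref{lem:round} gives $d(v,q)\le1/(2Z)$. Normalizing $v$ moves it by at most $1/(2Z)$. The total failure probability is below $0.01$ when $Z_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Run Algorithm~\ref{alg} with $n=\max\{\lceil n_0/(1-1/Z)\rceil,Z^{48}\}$. For large $C$, the pair $(n,Z)$ is admissible and $B\le Z$. The number of samples is at most $(1+2/Z)n\le(1+4/Z)n_0+2Z^{48}$. On the event of Theorem~\ref{thm:alg}, every symmetric $f$ satisfies $|f(\hat p)-f(q)|\le\omega_f(1/Z)$. Apply Theorem~\ref{thm:twin} to $p$ and $q$.
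\end{proof}

\section{Applications of the General Framework}\label{sec:appl}
It remains to find how much entropy and distance to uniformity can differ between twins. The next two lemmas give matching bounds. They do not involve algorithms, and we prove them in Appendix~\ref{app:appl}.

\begin{lemma}\label{lem:close}
If $(n,Z)$ is admissible and $p,q\in\Delta_N$ are $(n,Z)$-twins, then
\[
|H(p)-H(q)|\le\frac{CN}{n\log Z}+\frac1Z,\qquad d(p,q)\le C\sqrt{\frac N{n\log Z}}+\frac1Z .
\]
\end{lemma}

\begin{lemma}\label{lem:far}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $(n,Z)$ be admissible, let $L=\lceil3\log\Lambda\rceil$, and suppose $N/(c_0L)\le n\le Z^2N$. Then there are $(n,Z)$-twins $p,q$ and $(n,Z)$-twins $p',q'$ with
\[
H(p)-H(q)\ge\frac{c_0N}{nL}-\frac1Z,\qquad U(p')-U(q')\ge c_0\sqrt{\frac N{nL}}-\frac1Z .
\]
\end{lemma}

\subsection{Entropy estimation}
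\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
For the lower bound, take $Z=\lceil W\rceil$ and $n=\lfloor c_0N/(7\epsilon L)\rfloor$, with $L$ as in Lemma~\ref{lem:far}. If $c$ is small, then $Z$ and $N$ are large, and $N/(c_0L)\le n\le Z^2N$. The pair $(n,Z)$ is admissible, because $Z\le2N^{1/50}$ gives $n\ge Z^{48}$, and $\log_2(2nN)\le6\log N\le Z$. Also $1/Z<\epsilon$ and $\omega_H(1/Z)\le2\log N/Z\le2\epsilon$. Lemma~\ref{lem:far} gives twins with
\[
H(p)-H(q)>6\epsilon\ge2\epsilon+2\omega_H(1/Z).
\]
By Theorem~\ref{thm:twin}, the algorithm must use more than $(1-1/Z)n=\Omega(N/(\epsilon\log W))$ samples.

For the upper bound, let $C_0\ge96$ be a constant such that Algorithm~\ref{alg} uses at most $Z^{C_0}$ bits. Take $Z=\lfloor M^{1/C_0}\rfloor$ and $n=\lceil C_1N/(\epsilon\log Z)\rceil$, where $C_1$ is a large constant. If $C$ is large, then $Z\ge(\log N/\epsilon)^2$. Also $Z^{48}\le\sqrt N\le n$, so the pair is admissible for small $c$. By Theorem~\ref{thm:alg} and Lemma~\ref{lem:close}, with probability $0.99$,
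\[
|H(\hat p)-H(p)|\le O\Big(\frac N{n\log Z}\Big)+\frac{1+\log(NZ)}Z\le\epsilon .\qedhere
\]
\end{proof}

\subsection{Distance to uniformity estimation}
\begin{proof}[Proof of Theorem~\ref{thm:dtu}]
For the lower bound, take $Z=\lceil W\rceil$ and $n=\lfloor c_0^2N/(25\epsilon^2L)\rfloor$. The hypotheses of Lemma~\ref{lem:far} hold for the same reasons as above. We obtain twins with
\[
U(p')-U(q')\ge5\epsilon-1/Z>2\epsilon+2\omega_U(1/Z),
\]
and Theorem~\ref{thm:twin} gives the bound.

For the upper bound, take $Z=\lfloor M^{1/C_0}\rfloor$ as before, and $n=\lceil C_1N/(\epsilon^2\log Z)\rceil$. The pair is again admissible. By Theorem~\ref{thm:alg} and Lemma~\ref{lem:close}, with probability $0.99$ we have $d(\hat p,p)\le O(\sqrt{N/(n\log Z)})+2/Z\le\epsilon$.
\end{proof}

\begin{thebibliography}{BGMNW16}\small
\bibitem[ABIS19]{ABIS19} J.~Acharya, S.~Bhadane, P.~Indyk and Z.~Sun. Estimating entropy of distributions in constant space. \emph{NeurIPS}, 2019.
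\bibitem[ADOS17]{ADOS17} J.~Acharya, H.~Das, A.~Orlitsky and A.~T. Suresh. A unified maximum likelihood approach for estimating symmetric properties of discrete distributions. \emph{ICML}, 2017.
\bibitem[AMNW22]{AMNW22} M.~Aliakbarpour, A.~McGregor, J.~Nelson and E.~Waingarten. Estimation of entropy in constant space with improved sample complexity. \emph{NeurIPS}, 2022.
\bibitem[AMS99]{AMS99} N.~Alon, Y.~Matias and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 1999.
\bibitem[BGMNW16]{BGMNW16} M.~Braverman, A.~Garg, T.~Ma, H.~L. Nguyen and D.~P. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. \emph{STOC}, 2016.
\bibitem[BJKS04]{BJKS04} Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.}, 2004.
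\bibitem[CCM10]{CCM10} A.~Chakrabarti, G.~Cormode and A.~McGregor. A near-optimal algorithm for estimating the entropy of a stream. \emph{ACM Trans. Algorithms}, 2010.
\bibitem[CIW24]{CIW24} J.~Y. Chen, P.~Indyk and D.~P. Woodruff. Space-optimal profile estimation in data streams with applications to symmetric functions. \emph{ITCS}, 2024.
\bibitem[CJSS22]{CJSS22} M.~Charikar, Z.~Jiang, K.~Shiragur and A.~Sidford. On the efficient implementation of high accuracy optimality of profile maximum likelihood. \emph{NeurIPS}, 2022. arXiv:2210.06728.
\bibitem[CLM10]{CLM10} S.~Chien, K.~Ligett and A.~McGregor. Space-efficient estimation of robust statistics and distribution testing. \emph{ICS}, 2010.
\bibitem[CMVW16]{CMVW16} M.~Crouch, A.~McGregor, G.~Valiant and D.~P. Woodruff. Stochastic streams: sample complexity vs.\ space complexity. \emph{ESA}, 2016.
\bibitem[CSS19]{CSS19} M.~Charikar, K.~Shiragur and A.~Sidford. A general framework for symmetric property estimation. \emph{NeurIPS}, 2019. arXiv:2003.00844.
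\bibitem[CT06]{CT06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}, 2nd edition. Wiley, 2006.
\bibitem[DGKR19]{DGKR19} I.~Diakonikolas, T.~Gouleakis, D.~M. Kane and S.~Rao. Communication and memory efficient testing of discrete distributions. \emph{COLT}, 2019.
\bibitem[Din20]{Din20} I.~Dinur. On the streaming indistinguishability of a random permutation and a random function. \emph{EUROCRYPT}, 2020.
\bibitem[ET76]{ET76} B.~Efron and R.~Thisted. Estimating the number of unseen species: how many words did Shakespeare know? \emph{Biometrika}, 1976.
\bibitem[Han21]{Han21} Y.~Han. On the high accuracy limitation of adaptive property estimation. \emph{AISTATS}, 2021. arXiv:2008.11964.
\bibitem[HJW18]{HJW18} Y.~Han, J.~Jiao and T.~Weissman. Local moment matching: a unified methodology for symmetric functional estimation and distribution estimation under Wasserstein distance. \emph{COLT}, 2018.
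\bibitem[HNO08]{HNO08} N.~J.~A. Harvey, J.~Nelson and K.~Onak. Sketching and streaming entropy via approximation theory. \emph{FOCS}, 2008.
\bibitem[HO19]{HO19} Y.~Hao and A.~Orlitsky. The broad optimality of profile maximum likelihood. \emph{NeurIPS}, 2019.
\bibitem[HS21]{HS21} Y.~Han and K.~Shiragur. On the competitive analysis and high accuracy optimality of profile maximum likelihood. \emph{SODA}, 2021. arXiv:2004.03166.
\bibitem[JHW18]{JHW18} J.~Jiao, Y.~Han and T.~Weissman. Minimax estimation of the $L_1$ distance. \emph{IEEE Trans. Inf. Theory}, 2018.
\bibitem[JVHW15]{JVHW15} J.~Jiao, K.~Venkat, Y.~Han and T.~Weissman. Minimax estimation of functionals of discrete distributions. \emph{IEEE Trans. Inf. Theory}, 2015.
\bibitem[Val11]{Val11} P.~Valiant. Testing symmetric properties of distributions. \emph{SIAM J. Comput.}, 2011.
\bibitem[VV11a]{VV11a} G.~Valiant and P.~Valiant. Estimating the unseen: an $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. \emph{STOC}, 2011.
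\bibitem[VV11b]{VV11b} G.~Valiant and P.~Valiant. The power of linear estimators. \emph{FOCS}, 2011.
\bibitem[VV17]{VV17} G.~Valiant and P.~Valiant. Estimating the unseen: improved estimators for entropy and other properties. \emph{J. ACM}, 2017.
\bibitem[WY16]{WY16} Y.~Wu and P.~Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inf. Theory}, 2016.
\end{thebibliography}

\appendix
\section{Omitted Proof from Section~\ref{sec:prelims}}
\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $c_i(t)=\min\{1,(t-i+1)_+\}$. These functions are nondecreasing, and $\sum_{i\le k}c_i(t)=\min\{t,k\}$ for $t\ge0$. Hence $\sum_{i\le k}|c_i(t)-c_i(t')|\le|t-t'|$. Since $R_k(q)$ is the decreasing rearrangement of $q$, integrating this inequality proves the first claim.

For the second claim, $\sum_iu_i=\int T_h=\int x\,dh$. If $T_h(x)\ge i$, then $u_i>x$, because $T_h$ is a nonincreasing right-continuous step function. If $T_h(x)\le i-1$, then $u_i\le x$. So $\lfloor T_h\rfloor\le T_u\le\lceil T_h\rceil$, and both functions vanish for $x\ge b$.
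\end{proof}

\section{Omitted Proofs from Section~\ref{sec:appl}}\label{app:appl}
Both proofs use the variable $v=\sqrt{np_i}$, in which Poisson noise has constant scale.

\subsection{Twins have close property values}
\begin{proof}[Proof of Lemma~\ref{lem:close}]
Let $\sigma=\sum_i(p_i\delta_{\sqrt{np_i}}-q_i\delta_{\sqrt{nq_i}})$. This signed measure is supported on $(0,\sqrt\Lambda]$. It has total mass zero and total variation at most $2$. Moreover,
\begin{equation}\label{eq:count}
\int v^{-2}\,d|\sigma|\le2N/n,\qquad\int v^{-1}\,d|\sigma|\le2\sqrt{N/n}.
\end{equation}

Let $X\sim\Poi(v^2)$, and given $X$ let $\Gamma$ be a gamma variable with shape $X+1/2$ and unit scale. Then $\Gamma$ has the law of $(v+G)^2$ with $G\sim\mathcal N(0,1/2)$, since both have Laplace transform $(1+s)^{-1/2}e^{-v^2s/(1+s)}$. Thus $\E\cos(s\sqrt\Gamma)=e^{-s^2/4}\cos(sv)$. It follows that $\cos(sv)=e^{s^2/4}\sum_j\gamma_s(j)\,\poi(v^2,j)$ for coefficients with $|\gamma_s(j)|\le1$. Setting $s_0=2\sqrt{\log\Lambda}$, we get
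\begin{equation}\label{eq:cos}
\Big|\int\cos(sv)\,d\sigma(v)\Big|\le e^{s^2/4}\|\psi_n(p)-\psi_n(q)\|_1\le\Lambda^{-3}\qquad(0\le s\le s_0).
\end{equation}

\medskip\noindent\emph{Entropy.}
We have $H(q)-H(p)=2\int\log v\,d\sigma$. Define
\[
\Phi(v)=\int_0^{s_0}(1-\cos sv)\Big(1-\frac s{s_0}\Big)\frac{ds}s,\qquad\text{so that}\qquad\Phi'(v)=\frac1v-\frac{\sin s_0v}{s_0v^2}.
\]
Up to an additive constant, $\Phi(v)-\log v$ equals $\int_v^\infty\sin(s_0t)/(s_0t^2)\,dt$. Integration by parts bounds this by $2/(s_0v)^2$ in absolute value. By \eqref{eq:count}, replacing $\log v$ by $\Phi(v)$ changes the integral against $\sigma$ by at most $4N/(ns_0^2)$. By \eqref{eq:cos} and $1-\cos sv\le s^2\Lambda/2$,
\[
\Big|\int\Phi\,d\sigma\Big|\le\int_0^{s_0}\min\{s^2\Lambda,\Lambda^{-3}\}\frac{ds}s\le\frac{s_0}\Lambda\le\frac1{2Z}.
\]
This proves the first bound.

\medskip\noindent\emph{Sorted distance.}
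Let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$. Since $p$ and $q$ are twins, we may take $\varphi$ to be constant on $[\Lambda/n,\infty)$. Then $\sum_i(\varphi(p_i)-\varphi(q_i))=\int u\,d\sigma$, where $u(v)=\varphi(v^2/n)/(v^2/n)$. The function $u$ is even and $|u(v)|\le\min\{1,\Lambda/v^2\}$, so $\|u\|_{L^1(\R)}\le4\sqrt\Lambda$. For $0<x<x'$ we have $|\varphi(x)/x-\varphi(x')/x'|\le2(x'-x)/x'$. Hence $|u(v)-u(v')|\le4|v-v'|/v$ for $v>0$ and all real $v'\ne0$.

Let $\chi$ be the probability density proportional to $(\sin(s_0t/4)/t)^4$. Its Fourier transform is supported on $[-s_0,s_0]$, and $\int|t|\chi(t)\,dt\le C/s_0$. Thus $|u-u*\chi|(v)\le C/(s_0v)$. By Fourier inversion,
\[
u*\chi(v)=\frac1\pi\int_0^{s_0}\hat u(s)\hat\chi(s)\cos(sv)\,ds,\qquad|\hat u\hat\chi|\le4\sqrt\Lambda .
\]
Now \eqref{eq:count} and \eqref{eq:cos} give $|\int u\,d\sigma|\le C\sqrt{N/n}/s_0+Cs_0\Lambda^{-5/2}$. The last term is at most $1/Z$. Take the supremum over $\varphi$.
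\end{proof}

\subsection{Twins with distant property values}
\begin{proof}[Proof of Lemma~\ref{lem:far}]
\emph{Matching moments.}
For $0\le a\le L$, let $t_a=2+L^2\sin^2(\pi a/(2L))$, so that $2+a^2\le t_a\le3L^2$. Let $\ell_a$ be the Lagrange basis polynomials for these nodes. The signed measure
\[
\sigma=\delta_1-\sum_a\ell_a(1)\delta_{t_a}
\]
annihilates all polynomials of degree at most $L$. The nodes are the extremal points of the degree $L$ Chebyshev polynomial on $[2,2+L^2]$, and the numbers $\ell_a(1)$ alternate in sign. Interpolating that polynomial gives
\[
\sum_a|\ell_a(1)|=\cosh\big(L\,\mathrm{arccosh}(1+2/L^2)\big)\le\cosh2<4 .
\]
So the positive and negative parts $\sigma_+,\sigma_-$ have the same mass, which is at most $5/2$. For $s\ge0$, the interpolation error of $1/(t+s)$ is
\[
\int\frac{d\sigma(t)}{t+s}=\frac1{1+s}\prod_{a=0}^L\frac{t_a-1}{t_a+s}.
\]
This is positive, and for $s\le1$ it is at least the positive constant $\frac12\prod_{a\ge0}\frac{a^2+1}{a^2+3}$. Since
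\[
-\log t=\int_0^\infty\Big(\frac1{t+s}-\frac1{1+s}\Big)ds,\qquad t^{-1/2}=\frac1\pi\int_0^\infty\frac{ds}{\sqrt s\,(t+s)},
\]
both $\int-\log t\,d\sigma$ and $\int t^{-1/2}\,d\sigma$ exceed a positive absolute constant.

We now change measure as in \cite{WY16}. Let $\rho_0$ and $\rho_1$ be $\sigma_+(dt)/(3t)$ and $\sigma_-(dt)/(3t)$, each completed to a probability measure by an atom at zero. They are supported on $[0,3L^2]$, their moments agree up to order $L+1$, and their common mean is at most $1$. For an absolute constant $c_1>0$,
\begin{equation}\label{eq:gaps}
\int-t\log t\,d(\rho_0-\rho_1)\ge c_1,\qquad\int\sqrt t\,d(\rho_0-\rho_1)\ge c_1 .
\end{equation}

\medskip\noindent\emph{Constructing twins.}
Put $\beta=1/(300L)$, $\lambda=n/N$ and $k=\lfloor N/2\rfloor$. Fix $v_0\in\{0,\sqrt\lambda\}$. For $b\in\{0,1\}$, let $V_b=v_0\pm\sqrt{\beta t}$, where $t\sim\rho_b$ and the sign is uniform. Then $|V_b-v_0|\le\sqrt L/10$, and the moments of $V_0$ and $V_1$ agree up to order $2L$. Also $(v_0+\sqrt L)^2\le\Lambda$, because $\lambda\le Z^2$.

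Let $h_b$ be $k$ times the law of $V_b^2/n$, restricted to positive values. The two histograms have the same first moment, which is at most $k(\lambda+\beta)/n<1$. Extend each vector $R_k(h_b)$ to a distribution $p^b\in\Delta_N$, using one coordinate for the remaining mass and zeros elsewhere. By Lemma~\ref{lem:round}, $p^0$ and $p^1$ differ only in coordinates where both are at most $\Lambda/n$.

For any sequence $g$ with $|g|\le1$, the function $G(v)=v^2\sum_jg(j)\poi(v^2,j)$ is entire and satisfies $|G(v)|\le|v|^2e^{2(\mathrm{Im}\,v)^2}$. It is therefore bounded by $\Lambda e^{2L}$ on the disc $|v-v_0|\le\sqrt L$. Expand it at $v_0$. The terms of order at most $2L$ have equal expectations under $V_0$ and $V_1$, so Cauchy's estimates give
\[
|\E G(V_0)-\E G(V_1)|\le2\Lambda e^{2L}\sum_{j>2L}10^{-j}\le2\Lambda e^{-2L}\le2\Lambda^{-5}.
\]
Taking the supremum over $g$ yields $\|\psi_n(h_0)-\psi_n(h_1)\|_1\le2(k/n)\Lambda^{-5}\le2L\Lambda^{-5}$. By \eqref{eq:lip} and Lemma~\ref{lem:round}, rounding adds at most $6\Lambda^2/n$. The total is below $\Lambda^{-4}$, so $p^0$ and $p^1$ are twins.

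\medskip\noindent\emph{The gaps.}
Let $\varphi(x)=-x\log x$ or $\varphi(x)=|x-1/N|-1/N$. By \eqref{eq:parts} and Lemma~\ref{lem:round}, rounding changes $\int\varphi\,d(h_0-h_1)$ by at most $2\int_0^{\Lambda/n}|\varphi'|\le1/Z$. It remains to bound the gap before rounding.

For entropy, take $v_0=0$. The linear terms cancel, and by \eqref{eq:gaps} the gap is
\[
\frac{k\beta}n\int-t\log t\,d(\rho_0-\rho_1)\ge\frac{c_1k\beta}n=\Omega\Big(\frac N{nL}\Big).
\]
For distance to uniformity, take $v_0=\sqrt\lambda$. Given $t$, the average of $|V_b^2-\lambda|$ over the sign is $\max\{\beta t,2\sqrt{\lambda\beta t}\}$. This lies between $2\sqrt{\lambda\beta t}$ and $2\sqrt{\lambda\beta t}+\beta t$. Since $\lambda/\beta\ge300/c_0$, for small $c_0$ the gap is at least
\[
\frac kn\big(2c_1\sqrt{\lambda\beta}-\beta\big)\ge\frac{c_1k}n\sqrt{\lambda\beta}=\Omega\Big(\sqrt{\frac N{nL}}\Big).
\]
The implied constants are absolute, so the lemma holds for a sufficiently small $c_0$.
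\end{proof}

\end{document}
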